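\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title{\textbf{Ruelle-Pollicott resonances and exponential mixing for the measure of maximal entropy of Sinai billiards}}
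\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the measure of maximal entropy of the collision map of an arbitrary finite horizon Sinai billiard. We prove that correlations of Lipschitz observables have a Ruelle-Pollicott asymptotics with remainder $O(e^{-(h/2-\epsilon)n})$, where $h$ is the topological entropy. In particular, this measure is exponentially mixing. The resonances are given by the poles of the Artin-Mazur zeta function, and the same numbers count the periodic points up to a square-root error. The proof starts from a geometric fact: a minimal forbidden itinerary splits into two parts, each of which almost determines the other. We then turn this fact into a renewal equation for a finite matrix of holomorphic functions.
\end{abstract}

\section{Introduction}

For a smooth transitive Anosov diffeomorphism $f$, the decay of correlations of the measure of maximal entropy $\mu$ is understood in great detail. By \cite{BT,GL}, for smooth observables and every $\theta>0$ there is a finite expansion
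\begin{equation}\label{eq:RP}
\int\phi\,(\psi\circ f^n)\,d\mu=\int\phi\,d\mu\int\psi\,d\mu+\sum_{i,k}\xi_i^{\,n}n^kc_{i,k}(\phi,\psi)+O(\theta^n),
\end{equation}
with $|\xi_i|<1$. The numbers $\xi_i$ are the Ruelle-Pollicott resonances. The largest ones are governed by topology. On the two-torus, Baladi \cite{Ba}, Forni \cite{Fo} and Butterley, Kiamari and Liverani \cite{BKL} showed that correlations decay at least like $e^{-hn}$, where $h$ is the topological entropy. In any dimension, Galli \cite{Ga} proved that the resonances in an explicit annulus have the form $\Lambda e^{-h}$, with $\Lambda$ an eigenvalue of the action on de Rham cohomology. In view of the Lefschetz formula, the speed of mixing is thus controlled by numbers which also count periodic points.

The aim of this paper is to establish the same principle for Sinai billiards \cite{Si}, the basic mechanical example of hyperbolic dynamics. The collision map $T$ of such a billiard is discontinuous and has unbounded derivative. Its Liouville measure is exponentially mixing by the work of Young \cite{Yo}. The measure of maximal entropy was constructed much later.

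\begin{theorem}[\cite{BD,CD}]\label{thm:known}
The collision map of a finite horizon Sinai billiard has a unique measure of maximal entropy.
\end{theorem}

Baladi and Demers \cite{BD} proved this under a condition of sparse recurrence to the singularities, and Climenhaga and Day \cite{CD} removed the condition. The Banach spaces of \cite{BD} have logarithmic moduli of continuity and do not yield a spectral gap, so the question of exponential mixing was left open there. Demers and Korepanov \cite{DK} obtained polynomial rates under a stronger form of sparse recurrence, and superpolynomial rates under a further hypothesis on the table. To our knowledge, an exponential rate was not known for any table. For periodic points, \cite{BD,Bu} give the order of magnitude $e^{hn}$ under sparse recurrence. Exponential mixing is known for piecewise hyperbolic maps with bounded derivative \cite{De} and, up to a period, for smooth surface diffeomorphisms with positive entropy \cite{BCS}; see \cite{LT} for periodic orbits in the latter case. These results do not cover billiards.

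Let us describe our results, which are stated in full in Section \ref{sec:setup}. For every finite horizon Sinai billiard there is a finite or countable family of complex numbers $\Lambda_1=e^h>|\Lambda_2|\ge\dots>e^{h/2}$, with multiplicities $N_1=1,N_2,\dots$, such that for every $\epsilon>0$
\[
\#\Fix T^n=\sum_{|\Lambda_i|\ge e^{h/2+\epsilon}}N_i\Lambda_i^n+O\big(e^{(h/2+\epsilon)n}\big).
\]
Moreover, \eqref{eq:RP} holds for Lipschitz observables and every $\theta>e^{-h/2}$, with $\xi_i=\Lambda_ie^{-h}$. Exponential mixing of all orders and the central limit theorem follow. No recurrence condition is needed.

Since $T$ is discontinuous, it does not act on cohomology. We use instead the combinatorics of the itineraries which the table forbids. The domains of continuity of $T^n$ are lenses with two tips, and a past fails to connect with a future only if a tip is in the way. Consequently, a minimal forbidden word splits into two halves, each of which determines the other up to polynomially many choices. If a long word is covered by long minimal forbidden words, then at least half of its letters are determined when it is read in one of the two directions. Hence inclusion-exclusion over forbidden words converges in the disk $|z|<e^{-h/2}$.

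The inclusion-exclusion scheme is the cluster method of Goulden and Jackson \cite{GJ}. The picture of forbidden words as pairs formed by a past and a future goes back to the pruning fronts of \cite{CGP}, and subshifts with few forbidden words were studied by Pavlov \cite{Pa2}. The threshold $h/2$ appears, for a related reason, in the work of Burguet, Luo and Yang on surface diffeomorphisms \cite{BLY}.

The plan is the following. Section \ref{sec:setup} recalls the classical facts that we use and states the results. Section \ref{sec:lenses} describes the forbidden words. Section \ref{sec:mme} treats the growth of the language and the measure of maximal entropy. In Section \ref{sec:renewal} we derive the renewal equation and study its peripheral spectrum. The main results are proved in Section \ref{sec:proofs}, and two technical lemmas in Appendix \ref{sec:app}.

\begin{notation}
The letters $C$ and $c$ stand for positive constants whose value may change from line to line. Intervals of positions in a word are intervals of integers, and $|\cdot|$ denotes the length of a word or the cardinality of such an interval.
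\end{notation}

\section{Setup and results}\label{sec:setup}

Remove from $\T^2$ finitely many pairwise disjoint closed convex scatterers, with $C^3$ boundaries of strictly positive curvature. As in \cite{BD}, we assume \emph{finite horizon}: every straight line meets the interior of a scatterer. The collision space $M$ is a finite union of cylinders with coordinates $(r,\varphi)$, where $r$ is arclength and $\varphi\in[-\pi/2,\pi/2]$ is the angle of reflection. Let $T$ be the collision map, and put
\[
\cS_0=\partial M,\qquad \cS_{\pm n}=\bigcup_{i=0}^nT^{\mp i}\cS_0 .
\]
Then $T^n$ is a diffeomorphism from $M\setminus\cS_n$ onto $M\setminus\cS_{-n}$. For $n\ge1$, the connected components of these sets are called, respectively, the \emph{future cells} and the \emph{past cells} of order $n$.

There are constants $0<k_0<k_1$ such that the cones $\cC^u=\{k_0\le d\varphi/dr\le k_1\}$ and $\cC^s=\{-k_1\le d\varphi/dr\le-k_0\}$ have the following classical properties. Their time-reversed versions hold as well.
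\begin{itemize}
\item[(B1)] \emph{Hyperbolicity} \cite[Chapter 4]{CM}. There is $\lambda>1$ such that, if $v=(dr,d\varphi)$ and $dr\,d\varphi\ge0$, then $DT^nv\in\cC^u$ and $\|DT^nv\|\ge c\lambda^n\|v\|$ for $n\ge1$.
\item[(B2)] \emph{Continuation of singularities} \cite[Proposition 4.47]{CM}. The set $\cS_n$ is the union of $\cS_0$ and of finitely many piecewise $C^1$ monotone curves tangent to $\cC^s$, each joining the two boundary circles of a cylinder.
\item[(B3)] \emph{Linear complexity} \cite{BSC}, \cite[Section 5.1]{BD}. There are finitely many future cells of order $n$, and every point lies in the closure of at most $Cn$ of them.
\item[(B4)] \emph{Stable manifolds} \cite[Section 5.12]{CM}. Local stable manifolds are tangent to $\cC^s$ and disjoint from every $\cS_n$, $n\ge0$. Given $\beta>0$, there is $C_\beta$ with the following property. On any short segment tangent to $\cC^u$ and at distance at least $\beta$ from $\partial M$, the points whose local stable manifold does not extend to distance $\epsilon$ on both sides form a set of length at most $C_\beta\epsilon$.
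\item[(B5)] The Liouville probability $\mu_L=c\cos\varphi\,dr\,d\varphi$ is invariant, mixing and has positive entropy \cite{Si,CM}.
\end{itemize}

Following \cite{BD}, the topological entropy $h$ is the exponential growth rate of the number of future cells of order $n$. A point is \emph{regular} if it lies in no $\cS_n$, $n\in\Z$. We consider invariant measures carried by regular points.\footnote{Nothing is lost. The sets $\cS_0\cap T^{-n}\cS_0$, $n\geq1$, are finite, so an ergodic measure which charges $\cS_0$ is periodic.} We denote by $\mu$ the measure of maximal entropy and by $\Fix T^n$ the set of regular points fixed by $T^n$. The inverse of the Artin-Mazur zeta function is
\[
d(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n}\#\Fix T^n\Big).
\]

\subsection{Statement of the results}

In all statements, $T$ is the collision map of an arbitrary finite horizon Sinai billiard.

\begin{theorem}\label{thm:zeta}
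The function $d$ extends holomorphically to the disk $|z|<e^{-h/2}$. Its only zero with $|z|\le e^{-h}$ is a simple zero at $e^{-h}$. Let $\Lambda_1=e^h,\Lambda_2,\dots$ be the inverses of its zeros and $N_1=1,N_2,\dots$ their multiplicities. Then, for every $\rho\in(e^{h/2},e^h)$,
\[
\#\Fix T^n=e^{hn}+\sum_{i\ge2,\ |\Lambda_i|\ge\rho}N_i\Lambda_i^n+O(\rho^n).
\]
\end{theorem}

Our main result says that the numbers $\Lambda_i$ govern the correlations.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1]$ and $\theta\in(e^{-\alpha h/2},1)$. There are $C>0$ and bounded finite-rank bilinear forms $c_{i,k}$ on the space $C^\alpha(M)$ of $\alpha$-H\"older functions such that
\begin{multline*}
\Big|\int\phi\,(\psi\circ T^n)\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\\
-\sum_{i\ge2,\ |\Lambda_i|\ge\theta e^h}\ \sum_{k=0}^{N_i-1}(\Lambda_ie^{-h})^nn^kc_{i,k}(\phi,\psi)\Big|\le C\theta^n\|\phi\|_{C^\alpha}\|\psi\|_{C^\alpha}
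\end{multline*}
for all $n\ge0$ and all $\phi,\psi\in C^\alpha(M)$. For $\alpha=1$ the observables are Lipschitz.
\end{theorem}

\begin{corollary}\label{cor:mix}
The measure $\mu$ is exponentially mixing of all orders: for every $\alpha\in(0,1]$ there are $\theta<1$ and constants $C_k$ such that, for $n_1<\dots<n_k$,
\begin{equation}\label{eq:multi}
\Big|\int\prod_{i=1}^k\phi_i\circ T^{n_i}\,d\mu-\prod_{i=1}^k\int\phi_i\,d\mu\Big|\le C_k\,\theta^{\min(n_{i+1}-n_i)}\prod_{i=1}^k\|\phi_i\|_{C^\alpha}.
\end{equation}
Real H\"older observables satisfy the central limit theorem, possibly with zero variance.
\end{corollary}

\begin{remark}
The annulus in Theorem \ref{thm:main} depends on the table only through $h$. We do not claim that the exponent $1/2$ is optimal, nor that every $\Lambda_i$ appears with a nonzero coefficient.
\end{remark}

\section{Lenses and forbidden words}\label{sec:lenses}

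\subsection{Coordinates and the family of lenses}

We lift each cylinder of $M$ to the strip $\R\times[-\pi/2,\pi/2]\subset\R^2$ and use the coordinates
\[
\xi=\varphi+k_0r,\qquad\eta=\varphi-k_0r .
\]
A \emph{horizontal graph} is the graph of a $1$-Lipschitz function $\eta=g(\xi)$ over an interval. Its tangent vectors satisfy $dr\,d\varphi\ge0$. \emph{Vertical graphs} are defined by exchanging $\xi$ and $\eta$. The boundary lines $\xi+\eta=\pm\pi$ are of both kinds. For some $\kappa<1$, the cones are $\cC^u=\{0\le d\eta/d\xi\le\kappa\}$ and $\cC^s=\{0\le d\xi/d\eta\le\kappa\}$.

\begin{definition}
A \emph{vertical lens} is a set $F=\{\eta_0<\eta<\eta_1,\ f^-(\eta)<\xi<f^+(\eta)\}$, where $f^\pm$ are $1$-Lipschitz on $[\eta_0,\eta_1]$, with $f^-<f^+$ in the interior and $f^-=f^+$ at the endpoints. The graphs of $f^\pm$ are its \emph{sides}, and their two common points are its \emph{tips}. A \emph{horizontal lens} $P=\{\xi_0<\xi<\xi_1,\ p^-(\xi)<\eta<p^+(\xi)\}$ is defined symmetrically.
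\end{definition}

We extend $f^\pm$ to $1$-Lipschitz functions on $\R$ with $f^->f^+$ outside $[\eta_0,\eta_1]$. Then $F=\{f^-<\xi<f^+\}$ and $\ov F=\{f^-\le\xi\le f^+\}$. Notice that $\ov P$ is filled by the horizontal graphs of $p_t=(1-t)p^-+tp^+$, $0\le t\le1$, all of which run from tip to tip.

\begin{lemma}\label{lem:cells}
The lifts of future cells are vertical lenses and the lifts of past cells are horizontal lenses. They have uniformly bounded diameter and project injectively to $M$.
\end{lemma}

\begin{proof}
By (B2), the lift of $\cS_n$ consists of the boundary lines and of curves crossing the strip. There is such a curve already for $n=1$, because the rays leaving a scatterer of the periodic table in $\R^2$ cannot all hit the same scatterer. Prolong each curve outside the strip by two rays on which $\xi$ is constant. Together with the boundary lines, we get a locally finite family of vertical graphs over $\R$.

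Let $F$ be a component of their complement, contained in the strip. Let $f^-$ be the maximum of the graphs on the left of $F$, and $f^+$ the minimum of those on its right. Then $F$ is the part of $\{f^-<\xi<f^+\}$ lying over one component of $\{f^-<f^+\}$. It is trapped between two consecutive translates of a curve of $\cS_1$, which bounds its diameter. Being bounded, $F$ differs from its translates, hence it is disjoint from them. Past cells are treated by time reversal.
\end{proof}

Part (c) of the next lemma is the geometric core of the paper.

\begin{lemma}\label{lem:lens}
Let $P$ be a horizontal lens and $F$ a vertical lens.
\begin{itemize}
\item[(a)] A horizontal graph meets each of $F$ and $\ov F$ in a connected set. The same holds for a vertical graph and $P$, $\ov P$.
\item[(b)] Any two points of $P\cap F$ are joined inside $P\cap F$ by a horizontal or a vertical graph.
\item[(c)] Let $P'\subset P$ and $F'\subset F$ be a horizontal and a vertical lens with $P'\cap F\ne\emptyset$, $P\cap F'\ne\emptyset$ and $P'\cap F'=\emptyset$. Then $\ov F$ contains a tip of $P'$, or $\ov P$ contains a tip of $F'$.
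\end{itemize}
\end{lemma}

\begin{proof}
(a) Along a horizontal graph, both functions $\xi-f^\pm(\eta)$ are nondecreasing in $\xi$.

(b) By symmetry, assume that the segment joining the two points is a horizontal graph, say of the function $g$. For small $t>0$, the pointwise median of $g,p_t,p_{1-t}$ defines a horizontal graph which joins them inside $P$. By (a), it lies in $F$.

(c) Suppose that neither conclusion holds. Take a horizontal graph which runs inside $P'$ from tip to tip and passes through a point of $F$. By (a), its intersection with $\ov F$ is a compact arc $A$. This arc contains no tip, so $A\subset P'$. By the monotonicity used in (a), $A$ starts on the side $\xi=f^-(\eta)$ and ends on the side $\xi=f^+(\eta)$. In the same way we find a compact arc $B\subset F'\cap\ov P$ which joins the two sides of $P$.

Extend the function defining $A$ by constants and take its median with $p^-$ and $p^+$. This gives a horizontal graph $\widehat A\supset A$ which runs in $\ov P$ from tip to tip. By the intermediate value theorem, $B$ meets $\widehat A$ at some point $z$, and $z\in F'\subset F$. On $\widehat A$ we have $\xi\le f^-(\eta)$ before $A$ and $\xi\ge f^+(\eta)$ after $A$. Thus $z\in A$, and $z\in P'\cap F'$, a contradiction.
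\end{proof}

\subsection{The coding}

Our alphabet $\cA$ is the set of components of $M\setminus(\cS_{-1}\cup\cS_1)$. Fix a lift of each letter $a$. By Lemma \ref{lem:lens}(b), it equals $P_a\cap F_a$, where $P_a$ and $F_a$ are lifts of a past and a future cell of order one. In particular, $\cA$ is finite. A word $w=w_0\dots w_{n-1}$ is \emph{admissible} if $[w]=\bigcap_iT^{-i}w_i$ is nonempty. Let $\cL_n$ be the set of admissible words of length $n$, and put
\[
F(w)=T^{-1}[w],\qquad P(w)=T^n[w].
\]

\begin{lemma}\label{lem:words}
For $n\ge1$, the maps $w\mapsto F(w)$ and $w\mapsto P(w)$ are bijections from $\cL_n$ onto the future and the past cells of order $n+1$.
\end{lemma}

\begin{proof}
The sets $F(w)$ are open and partition $M\setminus\cS_{n+1}$, so it suffices to show that $[w]$ is connected. This is clear for $n=1$. Let $w=av$. By induction $F(v)$ is a future cell, and it has a lift $F\subset F_a$. Then $[w]=a\cap F(v)$ is the projection of $P_a\cap F$, which is connected by Lemma \ref{lem:lens}(b).
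\end{proof}

If $ua$ is admissible, let $P_a(u)$ be the lift of $P(u)$ inside $P_a$. If $av$ is admissible, let $F_a(v)$ be the lift of $F(v)$ inside $F_a$. For the empty word these symbols mean $P_a$ and $F_a$. The set $P_a(u)\cap F_a(v)$ projects onto $T^{|u|}[uav]$. Hence
\begin{equation}\label{eq:adm}
uav\text{ is admissible}\iff P_a(u)\cap F_a(v)\ne\emptyset .
\end{equation}

Let $ab$ be admissible. Then $T$ lifts to a diffeomorphism $\tau=\tau_{ab}\colon F_a\to P_b$. It extends to a homeomorphism $\ov{F_a}\to\ov{P_b}$. Indeed, in the periodic table all these trajectories join the same two scatterers, and among the rays which meet a strictly convex body, the first point of intersection depends continuously on the ray. The same applies to $\tau^{-1}$. For admissible $uab$ and $abv$, we have
\begin{equation}\label{eq:tau}
\tau(P_a(u)\cap F_a)=P_b(ua),\qquad\tau(F_a(bv))=P_b\cap F_b(v).
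\end{equation}
We say that an admissible word $uabv$ with $|u|=|v|$ is \emph{critical} if there is $z\in\partial F_a\cap\ov{P_a(u)}$ such that $\tau z\in\ov{F_b(v)}$.

\begin{lemma}\label{lem:critical}
There are at most $C(m+1)\#\cL_m$ critical words of length $2m+2$.
\end{lemma}

\begin{proof}
Fix $a$ and $b$. By Lemma \ref{lem:lens}(a), each of the sets $\partial F_a\cap\ov{P_a(u)}$ and $\tau^{-1}(\partial P_b\cap\ov{F_b(v)})$ is a union of at most two closed arcs, possibly points, of the Jordan curve $\partial F_a$. If two arcs meet, one contains an endpoint of the other. A word $u$ gives at most four endpoints, and by (B3) each of them is compatible with at most $C(m+1)$ words $v$. The other case is symmetric.
\end{proof}

Let $\Sigma\subset\cA^\Z$ be the set of sequences whose subwords are all admissible, and let $\sigma$ be the shift. Regular points are dense, so every admissible word occurs in $\Sigma$. By Lemma \ref{lem:words}, $\Sigma$ has entropy $h$.

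Monotone curves tangent to a cone have bounded length. Hence, by (B1), if $|u|=|v|=m$, then horizontal graphs in $F_a(v)$ and vertical graphs in $P_a(u)$ have length at most $C\lambda^{-m}$. By Lemma \ref{lem:lens}(b), the same bound holds for the diameter of $P_a(u)\cap F_a(v)$. For $x\in\Sigma$ we can therefore define
\[
\{\tilde\pi(x)\}=\bigcap_m\ov{P_{x_0}(x_{-m}\dots x_{-1})\cap F_{x_0}(x_1\dots x_m)} .
\]
Its projection $\pi\colon\Sigma\to M$ is H\"older continuous. The partition $\cA$ is generating, so $h>0$ by (B5).

Let $Z=\{x:\tilde\pi(x)\in\partial F_{x_0}\}$. By \eqref{eq:tau}, $\tau\tilde\pi(x)=\tilde\pi(\sigma x)$. If no shift of $x$ lies in $Z$, it follows that $\tilde\pi(\sigma^ix)\in P_{x_i}\cap F_{x_i}$ for all $i$, so $\pi(x)$ is a regular point with itinerary $x$. Thus $\pi$ is a Borel conjugacy between $\Sigma\setminus\bigcup_i\sigma^iZ$ and the regular set. For $x\in Z$, all the words $x_{-m}\dots x_{m+1}$ are critical. Lemma \ref{lem:critical} and the Shannon-McMillan-Breiman theorem give the first assertion below. The second follows from Lemma \ref{lem:critical} with $m=\lfloor n/2\rfloor$.

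\begin{corollary}\label{cor:coding}
Every ergodic measure on $\Sigma$ with entropy larger than $h/2$ gives zero mass to $Z$. Moreover, $0\le\#\Fix\sigma^n-\#\Fix T^n\le Cn^2\#\cL_{\lfloor n/2\rfloor}$.
\end{corollary}

\subsection{Minimal forbidden words}

A word is \emph{minimal forbidden} if it is not admissible but all its proper subwords are. Let $\cF_\ell$ be the set of such words of length $\ell$, and let $\cF=\bigcup_{\ell\ge3}\cF_\ell$.

\begin{proposition}\label{prop:halves}
Every $w\in\cF$ has a factorization $w=w^-w^+$ into two nonempty words, called its \emph{halves}, such that:
\begin{itemize}
\item[(a)] For every word $u$ and every $j\ge1$, at most $Cj$ words of length $j$ occur as prefixes of $w^+$, as $w$ ranges over the words of $\cF$ with $w^-=u$. The same holds for the suffixes of $w^-$ when $w^+$ is given.
\item[(b)] For $m\ge2$, consider the last $m$ letters of $w^-$ followed by the first $m$ letters of $w^+$. As $w$ ranges over the words of $\cF$ with $|w^\pm|\ge m$, this produces at most $Cm\,\#\cL_m$ different words.
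\end{itemize}
\end{proposition}

The two halves need not have the same length.

\begin{proof}
Let $w=w_0\dots w_{\ell-1}$. For $1\le k\le\ell-2$, put
\begin{align*}
P'_k&=P_{w_k}(w_0\dots w_{k-1}),&P_k&=P_{w_k}(w_1\dots w_{k-1}),\\
F'_k&=F_{w_k}(w_{k+1}\dots w_{\ell-1}),&F_k&=F_{w_k}(w_{k+1}\dots w_{\ell-2}).
\end{align*}
By minimality and \eqref{eq:adm}, these lenses satisfy the hypotheses of Lemma \ref{lem:lens}(c). So at least one of the following holds:
\[
(\mathrm A_k)\ \ \ov{F_k}\text{ contains a tip of }P'_k,\qquad\qquad(\mathrm A'_k)\ \ \ov{P_k}\text{ contains a tip of }F'_k .
\]
Let $k$ be the least index satisfying $(\mathrm A_k)$, with $k=\ell-1$ if there is none. Define $w^-=w_0\dots w_{k-1}$ and $w^+=w_k\dots w_{\ell-1}$.

(a) If $|w^+|\ge2$, then $(\mathrm A_k)$ holds. The word $w^-$ and the letter $w_k$ determine the two tips of $P'_k$. For $2\le j\le|w^+|$, one of them lies in the closure of $F_{w_k}(w_{k+1}\dots w_{k+j-2})$. By (B3), this leaves at most $Cj$ choices for $w_k\dots w_{k+j-1}$. If $|w^-|\ge2$, then $(\mathrm A'_{k-1})$ holds. The word $w^+$ and the letter $w_{k-1}$ determine the tips of $F'_{k-1}$, and we conclude in the same way. The case $j=1$ is trivial.

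(b) Now $2\le k\le\ell-2$. Let $a=w_{k-1}$ and $b=w_k$. Let $z\in\ov{F_k}$ be a tip of $P'_k$, and put $z'=\tau^{-1}z$. By \eqref{eq:tau}, $z'\in\ov{P'_{k-1}}$. We claim that $z'\in\partial F_a$.

Otherwise $\tau$ is a diffeomorphism near $z'$, and \eqref{eq:tau} gives $z'\in\ov{F_{k-1}}$. Since $(\mathrm A_{k-1})$ fails, $z'$ is not a tip of $P'_{k-1}$. Hence it is an interior point of a short horizontal graph contained in $\ov{P'_{k-1}}\cap F_a$. By (B1), the image of this graph is a horizontal graph in $\ov{P'_k}$ having $z$ as an interior point. This is impossible at a tip, and the claim follows.

Therefore $w_{k-m+1}\dots w_{k+m-2}$ is critical, and Lemma \ref{lem:critical} applies.
\end{proof}

\section{Growth and the measure of maximal entropy}\label{sec:mme}

We need the exact growth of the language, which is known from \cite{BD}, and a version of Theorem \ref{thm:known} for $\Sigma\times\Sigma$. We prove both from one gluing property. Given $\delta>0$, call a nonempty admissible word $w$ \emph{right-long} if the lifts of $P(w)$ have diameter at least $\delta$, and \emph{left-long} if the lifts of $F(w)$ do.

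\begin{lemma}\label{lem:glue}
For every $\delta>0$ there is an integer $g$ with the following property. If $u$ is right-long and $v$ is left-long, then $usv$ is admissible for some word $s$ of length $g$.
\end{lemma}

The proof is in Appendix \ref{sec:app}. By (B3) and compactness, there is a constant $K$ such that, for every $m\ge2$ and all sufficiently small $\delta$, a word which is not right-long has at most $Km$ admissible extensions by $m$ letters to the right. The same holds on the left. Fix $m$ so large that
\begin{equation}\label{eq:m}
Km\le e^{hm/3},\qquad mh-\log(Km)\ge\tfrac9{10}\log\#\cL_m ,
\end{equation}
and then fix $\delta$ and $g$.

\begin{proposition}\label{prop:growth}
We have $e^{hn}\le\#\cL_n\le Ce^{hn}$ and $\#\cF_\ell\le C\ell\,e^{h\ell/2}$.
\end{proposition}

\begin{proof}
The lower bound follows from submultiplicativity. Let $r_j$ and $l_j$ be the numbers of right-long and left-long words of length $j$, with $r_0=l_0=1$. Sorting words by their longest right-long prefix and using \eqref{eq:m}, we get $\#\cL_n\le C\sum_{j\le n}e^{h(n-j)/3}r_j$. The same holds with $l_j$. Lemma \ref{lem:glue} gives $r_il_j\le\#\cL_{i+j+g}$.

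Put $b_n=\max_{j\le n}e^{2h(n-j)/3}\#\cL_j$. The three inequalities above yield $\#\cL_n\,\#\cL_{n'}\le Cb_{n+n'+g}$, and hence $b_nb_{n'}\le Cb_{n+n'+g}$. Thus $b_{n-g}/C$ is supermultiplicative. Its growth rate is $h$, so it is at most $e^{hn}$. This proves the upper bound.

Finally, Proposition \ref{prop:halves}(a), applied to the shorter half, gives $\#\cF_\ell\le C\ell\sum_{k\le\ell/2}\#\cL_k$.
\end{proof}

The next proof follows an idea of Pavlov \cite{Pa1}.

\begin{proposition}\label{prop:unique}
The shift $\Sigma\times\Sigma$ has a unique measure of maximal entropy.
\end{proposition}

\begin{proof}
Let $\nu$ be such a measure. Each of its marginals $\nu'$ has entropy $h$. If $\beta$ is the $\nu'$-measure of the right-long words of length $n$, then
\[
mh\le H_{\nu'}(x_n\dots x_{n+m-1}\mid x_0\dots x_{n-1})\le\log(Km)+\beta\log\#\cL_m .
\]
Thus $\beta\ge9/10$ by \eqref{eq:m}. Call a word of $\Sigma\times\Sigma$ right-long if both its components are, and similarly on the left. For every length, each of these two classes has $\nu$-measure at least $4/5$. Moreover, a set $D$ of words of length $n$ with $\nu(D)\ge1/2$ has at least $ce^{2hn}$ elements, because
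\[
2hn\le\log2+\nu(D)\log\#D+(1-\nu(D))\log(Ce^{2hn}).
\]

Suppose that $\nu_1\ne\nu_2$ are ergodic measures of maximal entropy, and let $J$ be a large integer. By the ergodic theorem, there are $q$ and a set $E$ of words of length $q$ with $\nu_1(E^c),\nu_2(E)\le1/(10J)$. Consider words made of blocks of length $q$, separated by $g$ letters. For $1\le j<J$, let $U_j$ be the set of right-long words with $j$ blocks, all in $E$. Let $V_j$ be the set of left-long words with $J-j$ blocks, none in $E$. Then $\nu_1(U_j),\nu_2(V_j)\ge1/2$.

Lemma \ref{lem:glue}, applied to each component, glues any word of $U_j$ to any word of $V_j$. We obtain at least $ce^{2hn}$ words of length $n=J(q+g)-g$, with $c$ independent of $j$, $J$ and $q$. Exactly $j$ of their blocks lie in $E$, so different values of $j$ give different words. Hence $(J-1)ce^{2hn}\le(\#\cL_n)^2$. For large $J$ this contradicts Proposition \ref{prop:growth}.
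\end{proof}

It follows that $\Sigma$ has a unique measure of maximal entropy, which is ergodic. By Corollary \ref{cor:coding}, $\pi$ maps it to the unique measure of maximal entropy of $T$. We denote both by $\mu$. The measure of Proposition \ref{prop:unique} is $\mu\times\mu$.

\section{The renewal equation and its spectrum}\label{sec:renewal}

\subsection{Clusters of forbidden words}

Fix $\epsilon\in(0,h/20)$ and a large integer $N$, to be chosen in Lemma \ref{lem:scan}. A word or a sequence is \emph{locally admissible} if all its subwords of length at most $N+1$ are admissible. By Proposition \ref{prop:growth}, there are at most $C^{1+n/N}e^{hn}$ locally admissible words of length $n$, with $C$ independent of $N$.

An \emph{occurrence} in a locally admissible word is an interval of positions which carries a word of $\cF$. Occurrences have length at least $N+2$, and no occurrence contains another. The word is admissible exactly when it has no occurrence. Thus its indicator of admissibility equals
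\begin{equation}\label{eq:incl}
\sum_S(-1)^{\#S},
\end{equation}
where $S$ ranges over all sets of occurrences. The following lemma, proved in Appendix \ref{sec:app}, controls the cancellations in such sums.

\begin{lemma}\label{lem:signs}
Given a finite family of intervals of $\Z$ and a finite, possibly empty, interval $I$, the sum of $(-1)^{\#S}$ over the subfamilies $S$ which cover $I$ has modulus at most $1$. For a finite family of arcs of $\Z/n\Z$, the sum over the subfamilies which cover $\Z/n\Z$ has modulus at most $n^2+1$.
\end{lemma}

A \emph{pattern} in an interval $I$ is a family of subintervals $J_i$ of length larger than $N$, none containing another, with $\sum|J_i|\le2|I|$, each split into a left part $J_i^-$ and a right part $J_i^+$. We write $I^\pm=\bigcup_iJ_i^\pm$. A locally admissible word \emph{fits} the pattern if each $J_i$ is an occurrence whose halves occupy $J_i^-$ and $J_i^+$. A minimal cover of an interval by occurrences has multiplicity at most two. It therefore defines a pattern in any interval containing these occurrences.

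\begin{lemma}\label{lem:scan}
If $N$ is large enough, the following holds for every interval $I$.
\begin{itemize}
\item[(a)] There are at most $e^{\epsilon|I|}$ patterns in $I$.
\item[(b)] Fix a pattern, a subinterval $I'\subset I$, and the letters of $I$ to the left of $I'$. Among the words which fit, there are at most $Ce^{\epsilon|I|}e^{h|I'\setminus I^+|}$ possible restrictions to $I'$. The same holds with left and right exchanged and $I^-$ in place of $I^+$.
\end{itemize}
\end{lemma}

\begin{proof}
A pattern has $p\le2|I|/N$ intervals, and $\prod_iC|J_i|\le\exp(C'|I|N^{-1}\log N)$. It is determined by the set of left endpoints, the set of right endpoints and the splitting points. The usual bound on binomial coefficients gives (a).

For (b), fill in $I'$ from left to right. When the first empty position belongs to some $J_i^+$, the letters of $J_i^-$ are already known. By Proposition \ref{prop:halves}(a), there are at most $C|J_i|$ ways to fill in the rest of $J_i^+\cap I'$. Each $J_i$ is used at most once. The remaining set $I'\setminus I^+$ consists of at most $p+1$ intervals, which can be filled in at most $C^{p+1+|I|/N}e^{h|I'\setminus I^+|}$ ways.
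\end{proof}

From now on $N$ is fixed, and constants may depend on it. An occurrence \emph{blocks} the integer $t$ if it contains $[t-1,t+N]$. The integers that it blocks form a nonempty interval. An occurrence which does not block $t$ lies in exactly one of $(-\infty,t+N)$ and $[t,\infty)$.

We introduce two sequences of matrices indexed by $u,v\in\cL_N$. Consider the locally admissible words $w$ on $[0,n+N)$ which begin with $u$ and end with $v$. Let $G_n(u,v)$ be the number of those which are admissible. For $n\ge1$, let
\[
B_n(u,v)=\sum_w\ \sum_{S\text{ blocks }1,\dots,n-1}(-1)^{\#S}.
\]
Here $S$ blocks $t$ if one of its members does. Put $G(z)=\sum_{n\ge0}G_nz^n$ and $B(z)=\sum_{n\ge1}B_nz^n$.

\begin{proposition}\label{prop:renewal}
The matrix $B(z)$ is holomorphic for $|z|<e^{-h/2-2\epsilon}$, and $G$ extends meromorphically to this disk as
\[
G(z)=(\mathrm{Id}-B(z))^{-1}.
\]
\end{proposition}

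\begin{proof}
Insert \eqref{eq:incl} in the definition of $G_n$, $n\ge1$, and let $t\in[1,n]$ be the first positive integer which $S$ does not block. The pair $(w,S)$ splits into a pair on $[0,t+N)$ and a pair on $[t,n+N)$. The only constraint between them is that the words agree on $[t,t+N)$. Hence $G_n=\sum_{t=1}^nB_tG_{n-t}$, while $G_0=\mathrm{Id}$.

Let $n\ge2$. By Lemma \ref{lem:signs}, each word contributes at most $1$ to $|B_n(u,v)|$. A contributing word fits a pattern in $I=[0,n+N)$ with $I^+\cup I^-=I$. One of the sets $I^\pm$ contains at least half of $I$. Lemma \ref{lem:scan} then gives $|B_n(u,v)|\le Ce^{(h/2+2\epsilon)n}$.
\end{proof}

\subsection{Peripheral spectrum}

The matrices $B_n$ have entries of both signs, so Perron-Frobenius theory does not apply. We use instead Proposition \ref{prop:unique} and an exchange of tails.

\begin{proposition}\label{prop:peripheral}
The only zero of $\det(\mathrm{Id}-B(z))$ with $|z|\le e^{-h}$ is a simple zero at $e^{-h}$. The limit $c_0=\lim e^{-hn}\#\cL_n$ exists and is positive.
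\end{proposition}

\begin{proof}
The zeros of the determinant are the poles of $G$. By Proposition \ref{prop:growth}, $\|G(z)\|\le C/(1-|z|e^h)$ for $|z|<e^{-h}$. So $G$ has no pole in this disk and only simple poles on its boundary. Consequently
\begin{equation}\label{eq:periph}
e^{-hn}G_n=\sum_\zeta\zeta^n\Pi_\zeta+o(1),
\end{equation}
for finitely many $\zeta$ of modulus one and nonzero matrices $\Pi_\zeta$.

Fix integers $p,q,p',q'\ge0$ and words $u,v,u',v'\in\cL_N$. We claim that
\begin{equation}\label{eq:minor}
G_{n+p+q}(u,v)\,G_{n+p'+q'}(u',v')=G_{n+p+q'}(u,v')\,G_{n+p'+q}(u',v)+o(e^{2hn}).
\end{equation}
Call $X_n$ and $Y_n$ the two products. The number $X_n$ counts pairs of admissible words $(w,w')$, placed on $[-p,n+N+q)$ and $[-p',n+N+q')$, with prescribed first and last $N$ letters. Fix $j\ge1$, and consider the triples $(w,w',t)$ such that $N\le t\le n-j$ and $w=w'$ on $[t,t+j)$. For $\mu\times\mu$, such a coincidence has probability
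\[
\gamma_j=\sum_{s\in\cL_j}\mu(s)^2\ge1/\#\cL_j\ge ce^{-hj}.
\]
The pairs for which the frequency of coincidences differs from $\gamma_j$ by a fixed amount have growth rate smaller than $2h$. Otherwise, the construction in the proof of the variational principle \cite[Theorem 8.6]{Wa} would give a second measure of maximal entropy on $\Sigma\times\Sigma$. Hence there are $n(\gamma_jX_n+o(e^{2hn}))$ triples. The analogous count holds for $Y_n$.

In each triple, exchange the parts of $w$ and $w'$ to the right of $[t,t+j)$. This operation is injective, and it yields a triple for $Y_n$ unless one of the new words is not admissible. In that case, this word contains a minimal forbidden word of some length $\ell>j$ on an interval containing $[t-1,t+j]$. We count such triples by choosing $t$, the interval, the forbidden word, the two admissible words on either side of it, and the two admissible parts of the other new word outside $[t,t+j)$. By Proposition \ref{prop:growth}, there are at most
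\[
Cn\sum_{\ell>j}\ell\cdot\ell e^{h\ell/2}\cdot e^{h(n-\ell)}\cdot e^{h(n-j)}\le Cn\,\gamma_j\,e^{-hj/3}e^{2hn}
\]
of them, with $C$ independent of $j$. Thus $\limsup e^{-2hn}(X_n-Y_n)\le Ce^{-hj/3}$. Letting $j\to\infty$ and exchanging the roles of $X_n$ and $Y_n$, we obtain \eqref{eq:minor}.

Now let $n\to\infty$ along a sequence on which $\zeta^n\to1$ for all $\zeta$ in \eqref{eq:periph}. By \eqref{eq:minor}, the matrix $\sum_\zeta\zeta^{p+q}\Pi_\zeta(u,v)$, with rows $(p,u)$ and columns $(q,v)$, has rank at most one. The sequences $(\zeta^p)_{p\ge0}$ are linearly independent, so its rank is $\sum_\zeta\operatorname{rank}\Pi_\zeta$. On the other hand, the entries of $e^{-hn}G_n$ have sum at least $1$. Hence \eqref{eq:periph} has exactly one term, with $\zeta=1$, and $\Pi_1$ has rank one. It follows that $\det G$ has a simple pole at $e^{-h}$. Summing the entries in \eqref{eq:periph} gives the last assertion.
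\end{proof}

\section{Proofs of Theorems \ref{thm:zeta}, \ref{thm:main} and Corollary \ref{cor:mix}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
By inclusion-exclusion, $\#\Fix\sigma^n=\sum_x\sum_S(-1)^{\#S}$. Here $x$ ranges over the locally admissible sequences of period $n$, and $S$ over the sets of occurrences in $x$ modulo translation by $n$. There are at most $n$ such classes of occurrences.

Consider first the terms in which some integer is not blocked. Cut $(x,S)$ at all such integers, and list the pieces starting from the last cut in $(-\infty,0]$. These terms add up to
\[
\sum_{k\ge1}\ \sum_{n_1+\dots+n_k=n}n_1\tr(B_{n_1}\cdots B_{n_k}).
\]
This is the coefficient of $z^n$ in $\tr(zB'(z)G(z))=-z\frac{d}{dz}\log\det(\mathrm{Id}-B(z))$.

By Lemma \ref{lem:signs}, the other terms contribute at most $n^2+1$ times the number of sequences $x$ which are covered by their occurrences. We count these for $n\ge3$, in two cases.

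Suppose that $x$ contains a word $w\in\cF$ of length larger than $n$. Any $n$ consecutive letters of $w$ determine $x$ up to $n$ shifts. If one half of $w$ has length at most $n/2$, we choose that half and then the adjacent letters by Proposition \ref{prop:halves}(a). Otherwise we use Proposition \ref{prop:halves}(b) with $m=\lceil n/2\rceil$. In total, there are at most $Cn^2e^{hn/2}$ such sequences.

Suppose now that all occurrences have length at most $n$. Choose one of them, $J$, of length $\ell$. There are at most $Cn\ell e^{h\ell/2}$ choices for its position modulo $n$ and its letters. Let $I'$ be the gap between $J$ and $J+n$, and put $I=J\cup I'\cup(J+n)$, so that $|I|\le2n$. Since occurrences are not nested, those which meet $I'$ lie in $I$. Thus $x$ fits a pattern in $I$ with $I'\subset I^+\cup I^-$. The letters of $I$ on both sides of $I'$ are known. By Lemma \ref{lem:scan}, there are at most $Ce^{4\epsilon n}e^{h(n-\ell)/2}$ ways to fill in $I'$.

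Together with Corollary \ref{cor:coding}, these bounds show that $\#\Fix T^n$ differs from the above coefficient by $O(e^{(h/2+5\epsilon)n})$. Therefore
\begin{equation}\label{eq:det}
d(z)=e^{H(z)}\det(\mathrm{Id}-B(z)),
\end{equation}
with $H$ holomorphic for $|z|<e^{-h/2-5\epsilon}$. As $\epsilon$ is arbitrary, $d$ extends to $|z|<e^{-h/2}$. Proposition \ref{prop:peripheral} describes its zeros in $|z|\le e^{-h}$. The asymptotic formula follows from the residue theorem applied to $z^{-n}d'(z)/d(z)$ on a circle of radius slightly larger than $1/\rho$.
\end{proof}

To treat correlations, we need a notion of regularity on $\Sigma$. For a continuous function $\Phi$ and $j\ge0$, let
\[
V_j^+(\Phi)=\sup_{x\in\Sigma}\sum_{v\in\cA^j}\osc\{\Phi(y):y\in\Sigma,\ y_i=x_i\text{ for }i\le0,\ y_1\dots y_j=v\},
\]
where $\osc$ denotes the diameter and $\osc\emptyset=0$. Define $V_j^-$ by reversing time, and set
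\[
\|\Phi\|_\alpha^\pm=\sup|\Phi|+\sup_{j\ge0}\frac{V_j^\pm(\Phi)}{(j+1)e^{(1-\alpha)hj}} .
\]

\begin{lemma}\label{lem:var}
For $\phi\in C^\alpha(M)$, we have $\|\phi\circ\pi\|_\alpha^\pm\le C\|\phi\|_{C^\alpha}$.
\end{lemma}

\begin{proof}
Fix $x$. The closed lenses $\ov{P_{x_0}(x_{-m}\dots x_{-1})}$ are nested and their vertical widths tend to zero. So their intersection $W$ is a horizontal graph of bounded length. For each $v$, the relevant points $\tilde\pi(y)$ lie in $W_v=W\cap\ov{F_{x_0}(v)}$. By Lemma \ref{lem:lens}(a) the sets $W_v$ are arcs, and by (B3) they cover each point at most $C(j+1)$ times. Their total length is therefore at most $C(j+1)$. H\"older's inequality gives
\[
\sum_v(\operatorname{diam}W_v)^\alpha\le C(j+1)^\alpha(\#\cL_j)^{1-\alpha},
\]
and Proposition \ref{prop:growth} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:var}, it is enough to prove the expansion on $\Sigma$, for continuous functions with $\|\Phi\|^+_\alpha\le1$ and $\|\Psi\|_\alpha^-\le1$. Choose $\epsilon$ so small that $\theta_0=e^{-\alpha h/2+5\epsilon}$ is smaller than $\theta$. Let $n\ge0$ and $n'=n+N-1$.

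\smallskip
\noindent\emph{Step 1: Approximation by finite words.}
For an admissible word $w$ on $[-p,j]$, with $p,j\ge0$, choose once and for all a point of its cylinder, and let $\Phi(w)$ be the value of $\Phi$ there. Define $\Psi(w)$ in the same way for words on $[n'-k,n'+q]$, taking the position $n'$ as origin. Put
\[
X^{p,q}_n=e^{-h(p+q)}\sum_{w\text{ admissible on }[-p,n'+q]}\Phi(w)\Psi(w).
\]
We claim that
\begin{equation}\label{eq:limit}
\lim_{R\to\infty}\frac1{R^2}\sum_{R\le p,q<2R}X_n^{p,q}=c_0e^{h(n+N)}\int\Phi\,(\Psi\circ\sigma^{n'})\,d\mu .
\end{equation}
Indeed, give the weight $R^{-2}e^{-h(p+q)}$ to one point of each of these cylinders. By Proposition \ref{prop:peripheral}, the total mass tends to $c_0e^{h(n+N)}$. Any weak limit is invariant, because the shift replaces $(p,q)$ by $(p+1,q-1)$. By Proposition \ref{prop:growth}, it gives mass $O(e^{-h\ell})$ to cylinders of length $\ell$. So its normalization has entropy $h$ and equals $\mu$.

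\smallskip
\noindent\emph{Step 2: The cluster expansion.}
For a word $w$ on $[-p,n'+q]$, define
\begin{gather*}
\Phi_0(w)=\Phi(w|_{[-p,0]}),\qquad\Phi_{n'+1}(w)=\Phi(w)-\Phi(w|_{[-p,n']}),\\
\Phi_j(w)=\Phi(w|_{[-p,j]})-\Phi(w|_{[-p,j-1]})\qquad(1\le j\le n').
\end{gather*}
A term is declared to be zero if it involves a word which is not admissible. Thus $\Phi(w)=\sum_j\Phi_j(w)$ for admissible $w$. Define $\Psi_k$ symmetrically, reading leftwards from $n'$.

For $j\ge1$, the number $|\Phi_j(w)|$ is at most the oscillation $\omega_j(w)$ of $\Phi$ on the cylinder of $w|_{[-p,j-1]}$. If $p$ is large enough, depending on $j$ and $\Phi$, then for every $w|_{[-p,0]}$
\begin{equation}\label{eq:omega}
\sum_{w_1\dots w_{j-1}}\omega_j(w)\le2j\,e^{(1-\alpha)hj}.
\end{equation}
This follows from compactness: the left side is a locally constant function of the past, and as $p\to\infty$ it decreases to a limit which is at most $V^+_{j-1}(\Phi)$.

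Extend the sum defining $X_n^{p,q}$ to all locally admissible words whose restrictions to $[-p,N)$ and $[n,n'+q]$ are admissible, and insert \eqref{eq:incl}. We get a sum of terms $(-1)^{\#S}\Phi_j(w)\Psi_k(w)$. In such a term, call $t\in[0,n]$ \emph{free} if
\[
S\text{ does not block }t,\qquad j<t+N,\qquad n'-k\ge t .
\]
If free integers exist, cut the term at the first and at the last of them, as in Proposition \ref{prop:renewal}. The factor $\Phi_j$ depends only on the left piece and $\Psi_k$ only on the right piece, while $S$ is unrestricted on the middle piece. Hence
\begin{equation}\label{eq:split}
X_n^{p,q}=\sum_{t+s+t'=n}\mathbf l^{\,p}_t\,G_s\,\mathbf r^{\,q}_{t'}+E_n^{p,q},
\end{equation}
where $E_n^{p,q}$ collects the terms with no free integer. The row vector $\mathbf l^{\,p}_t$ has entries
\[
\mathbf l^{\,p}_t(u)=e^{-hp}\sum(-1)^{\#S}\Phi_j(w),\qquad u\in\cL_N .
\]
Here $w$ ranges over the locally admissible words on $[-p,t+N)$ which end with $u$ and are admissible on $[-p,N)$. The index $j$ is smaller than $t+N$, and $S$ blocks every $i\in[0,t)$ with $j<i+N$. This vector is linear in $\Phi$ and does not depend on $n$, $q$ or $\Psi$. The column vector $\mathbf r^{\,q}_{t'}$ is its mirror image.

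\smallskip
\noindent\emph{Step 3: The estimates.}
We show that, for each $n$ and all sufficiently large $p$ and $q$,
\begin{equation}\label{eq:bounds}
|E_n^{p,q}|,\ \|\mathbf l_n^{\,p}\|,\ \|\mathbf r_n^{\,q}\|\le C(\theta_0e^h)^n,
\end{equation}
with $C$ independent of $n,p,q,\Phi,\Psi$.

Fix $w$, $j$ and $k$ in $E_n^{p,q}$. The set $S$ is required to block a certain interval of integers. By Lemma \ref{lem:signs}, the sum over $S$ has modulus at most $|\Phi_j(w)\Psi_k(w)|$. It vanishes unless the interval $(j,n'-k)$ is covered by occurrences. Choose a minimal such cover, and let $I$ be the union of $[0,n']$ and its members. Then $w$ fits a pattern in $I$ such that the two sets
\[
I_*^+=I^+\cup[0,j),\qquad I_*^-=I^-\cup(n'-k,n']
\]
cover all but at most two points of $I$.

Now fix $j$, $k$, $I$ and the pattern, and sum over $w$. By symmetry, assume that $|I_*^+|\ge|I|/2-1$. Bound $|\Psi_k|$ by $2$ and fill in $w$ from left to right. The two parts of $w$ outside $I$ are admissible, and we count them by Proposition \ref{prop:growth}. On $I\cap(-\infty,0]$ we use Lemma \ref{lem:scan}(b). On $[1,j)$ we use \eqref{eq:omega}, or simply $|\Phi_j|\le2$ if this interval is empty. On the rest of $I$ we use Lemma \ref{lem:scan}(b) again. The result is at most
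\[
Ce^{h(p+q+n-|I|)}\,e^{2\epsilon|I|}\,e^{h|I\setminus I_*^+|}\,(j+1)e^{(1-\alpha)hj}\le C(n+1)\,e^{h(p+q+n)}\,e^{(2\epsilon-\alpha h/2)|I|},
\]
because $j\le|I_*^+|$. There are $O((n+1)^2)$ pairs $(j,k)$. For each $\ell>n'$ there are at most $\ell$ intervals $I$ of length $\ell$, each with at most $e^{\epsilon\ell}$ patterns. Summing over these choices proves the bound on $E_n^{p,q}$.

For $\mathbf l_n^{\,p}$ with $n\ge1$, the word ends at $n'$ and the interval $(j,n']$ is covered by occurrences. The same count applies, with $k=q=0$ and no factor $\Psi_k$. The case $n=0$ follows from Proposition \ref{prop:growth}. The vector $\mathbf r_n^{\,q}$ is treated symmetrically.

\smallskip
\noindent\emph{Step 4: Conclusion.}
Average \eqref{eq:split} over $R\le p,q<2R$ and let $R\to\infty$ along a fixed nonprincipal ultrafilter. We obtain limits $\mathbf l_t$, $\mathbf r_t$ and $E_n$ which satisfy \eqref{eq:bounds}. The first two are linear in $\Phi$ and $\Psi$, respectively. Their generating functions $\mathbf l(z)$, $\mathbf r(z)$ and $E(z)$ are holomorphic for $|z|<(\theta_0e^h)^{-1}$, with locally uniform bounds independent of $\Phi$ and $\Psi$. By \eqref{eq:limit},
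\[
c_0e^{hN}\sum_{n\ge0}(e^hz)^n\int\Phi\,(\Psi\circ\sigma^{n+N-1})\,d\mu=\mathbf l(z)\,(\mathrm{Id}-B(z))^{-1}\,\mathbf r(z)+E(z).
\]
By \eqref{eq:det} and Cramer's rule, the right side is meromorphic in that disk, with poles only at the points $1/\Lambda_i$ and of order at most $N_i$. The principal parts involve finitely many derivatives of $\mathbf l$ and $\mathbf r$ at these points. Hence their coefficients are bounded bilinear forms of finite rank.

Apply the residue theorem on a circle of radius slightly larger than $(\theta e^h)^{-1}$. After the shift of the index by $N-1$, this gives the stated expansion, with a constant term coming from the simple pole at $e^{-h}$. All other terms tend to zero. By ergodicity, the constant equals $\int\Phi\,d\mu\int\Psi\,d\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mix}]
For $\beta\in(0,1]$, let $\mathcal H_\beta$ be the Banach algebra of functions on $\Sigma$ whose oscillation on cylinders over $[-m,m]$ is $O(e^{-\beta hm})$. For small $\beta$, the map $\phi\mapsto\phi\circ\pi$ is bounded from $C^\alpha(M)$ to $\mathcal H_\beta$. If $\Phi_i\in\mathcal H_\beta$ and $m_i\ge0$, Proposition \ref{prop:growth} gives
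\[
\Big\|\prod_{i=1}^k\Phi_i\circ\sigma^{\mp m_i}\Big\|_\beta^\pm\le C_k\prod_{i=1}^k\|\Phi_i\|_{\mathcal H_\beta},
\]
uniformly in the $m_i$. The preceding proof shows that, for some $\theta<1$,
\[
\Big|\int\Phi\,(\Psi\circ\sigma^n)\,d\mu-\int\Phi\,d\mu\int\Psi\,d\mu\Big|\le C\theta^n\|\Phi\|_\beta^+\|\Psi\|_\beta^- .
\]
Splitting off one factor at a time, we obtain \eqref{eq:multi} on $\mathcal H_\beta$, hence on $C^\alpha(M)$.

Bj\"orklund and Gorodnik \cite{BG} proved that exponential mixing of all orders, on a Banach algebra of bounded functions on which the dynamics and its inverse act boundedly, implies the central limit theorem for its real elements. This applies to $\mathcal H_\beta$.
\end{proof}

\appendix
\section{Technical results}\label{sec:app}

The use of the Liouville measure to connect long cells follows \cite[Section 7.12]{CM} and \cite[Section 5]{BD}. Here Lemma \ref{lem:lens}(c) takes the place of Cantor rectangles.

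\begin{proof}[Proof of Lemma \ref{lem:glue}]
We first construct finitely many sets $A_i$ of positive Liouville measure with the following property: for every right-long $u$ there is $i$ such that the local stable manifold of every point of $A_i$ meets $P(u)$.

By the proof of Lemma \ref{lem:cells}, the sides of a lift of $P(u)$ are graphs with slope in $[0,\kappa]$, except possibly for an initial piece of the lower side and a final piece of the upper side. These pieces lie on the lower and the upper boundary line, respectively. If both are present, the rest of each side crosses the whole strip. Otherwise, one side has slope in $[0,\kappa]$ from tip to tip. In both cases, a side contains a graph $\Gamma$ with slope in $[0,\kappa]$, over an interval of length $\delta'$ and at distance at least $\delta'$ from the boundary, where $\delta'>0$ depends only on $\delta$.

Modulo deck translations, such graphs form a compact family in the uniform topology. It thus suffices to find, for each $\Gamma$, a set $A$ of positive measure whose stable manifolds cross every graph of the family close to $\Gamma$ at an interior point. Take an interior point of differentiability of $\Gamma$, and the tangent segment $L$ of small length $s$ centered there. By (B4), on each segment parallel and close to $L$, at least half of the points have a stable manifold extending to distance $cs$ on both sides, with $c$ independent of $s$. Let $A$ be the set of these points, for the segments within distance $c's$ of $L$, where $c'\ll c$. It has positive measure by Fubini's theorem. Near $L$, the graph $\Gamma$ stays within $o(s)$ of its tangent line. Since the cones are uniformly transverse, $A$ has the required property for small $s$.

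By time reversal we obtain finitely many sets $A'_j$, whose local unstable manifolds play the same role for $F(v)$, with $v$ left-long. By (B5), there is $c>0$ such that $\mu_L(A_i\cap T^{-2n-2}A'_j)\ge c$ for all $i,j$ and all large $n$.

Fix $u$, $v$ and the corresponding indices $i$, $j$. Let $z$ be a regular point of this intersection, and write its itinerary at times $1,\dots,2n+1$ as $ses'$, with $e\in\cA$ and $|s|=|s'|=n$. The stable manifold of $z$ lies in $F(ses')$, so this open set meets $P(u)$. Hence $uases'$ is admissible for some letter $a$. Likewise, $ses'bv$ is admissible for some letter $b$.

Suppose that $uases'bv$ is not admissible. By Lemma \ref{lem:lens}(c), either $\ov{F_e(s')}$ contains a tip of $P_e(uas)$, or $\ov{P_e(s)}$ contains a tip of $F_e(s'bv)$. By (B3), the first alternative leaves at most $Cn$ choices of $es'$ for each $s$. The second leaves at most $Cn$ choices of $se$ for each $s'$.

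Let $h_L>0$ be the entropy of $\mu_L$. By the Shannon-McMillan-Breiman theorem, outside a set of points of measure $o(1)$, the words $s$ and $s'$ belong to a collection of at most $e^{1.1h_Ln}$ words, and $\mu_L([ses'])\le e^{-1.9h_Ln}$. So the two alternatives occur on a set of measure at most $o(1)+Cne^{-0.8h_Ln}$, uniformly in $u$ and $v$. For large $n$ this is smaller than $c$, and the lemma holds with $g=2n+3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:signs}]
We argue by induction on the number of intervals. If $I$ is empty, the sum is $0$ or $1$. If no interval contains $\min I$, it is $0$. Otherwise, among the intervals containing $\min I$, let $J$ have the smallest right endpoint. The covers which use another interval containing $\min I$ cancel in pairs, by adding or removing $J$. The remaining covers consist of $J$ and of a cover of $I\setminus J$ by intervals not containing $\min I$. The induction hypothesis applies to these.

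On $\Z/n\Z$, the subfamilies containing an arc equal to the whole circle contribute $0$ or $-1$ in total. For the other subfamilies, lift the arcs containing $0$ to intervals of $\Z$ containing $0$, and sort the covers according to the union $U$ of these lifts. There are at most $n^2$ possibilities for $U$. For each of them the sum is a product of two sums of the first kind. One runs over the covers of $U$ by lifts contained in $U$. The other runs over the covers of the complement of the projection of $U$ by arcs not containing $0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ba} V.~Baladi, There are no deviations for the ergodic averages of Giulietti-Liverani horocycle flows on the two-torus, \emph{Ergodic Theory Dynam. Systems} 42 (2022).
\bibitem{BD} V.~Baladi and M.~F.~Demers, On the measure of maximal entropy for finite horizon Sinai billiard maps, \emph{J. Amer. Math. Soc.} 33 (2020).
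\bibitem{BT} V.~Baladi and M.~Tsujii, Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms, \emph{Ann. Inst. Fourier} 57 (2007).
\bibitem{BG} M.~Bj\"orklund and A.~Gorodnik, Central limit theorems for group actions which are exponentially mixing of all orders, \emph{J. Anal. Math.} 141 (2020).
\bibitem{BSC} L.~A.~Bunimovich, Ya.~G.~Sinai and N.~I.~Chernov, Markov partitions for two-dimensional hyperbolic billiards, \emph{Russian Math. Surveys} 45 (1990).
\bibitem{BLY} D.~Burguet, C.~Luo and D.~Yang, Effective SPR property for surface diffeomorphisms and three-dimensional vector fields, arXiv:2512.03515.
\bibitem{BKL} O.~Butterley, N.~Kiamari and C.~Liverani, Locating Ruelle-Pollicott resonances, \emph{Nonlinearity} 35 (2022).
\bibitem{Bu} J.~Buzzi, The degree of Bowen factors and injective codings of diffeomorphisms, \emph{J. Mod. Dyn.} 16 (2020).
\bibitem{BCS} J.~Buzzi, S.~Crovisier and O.~Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.
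\bibitem{CM} N.~Chernov and R.~Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.
\bibitem{CD} V.~Climenhaga and J.~Day, Every finite horizon Sinai billiard map has a unique measure of maximal entropy, arXiv:2604.25881.
\bibitem{CGP} P.~Cvitanovi\'c, G.~H.~Gunaratne and I.~Procaccia, Topological and metric properties of H\'enon-type strange attractors, \emph{Phys. Rev. A} 38 (1988).
\bibitem{De} M.~F.~Demers, Uniqueness and exponential mixing for the measure of maximal entropy for piecewise hyperbolic maps, \emph{Discrete Contin. Dyn. Syst.} 41 (2021).
\bibitem{DK} M.~F.~Demers and A.~Korepanov, Rates of mixing for the measure of maximal entropy of dispersing billiard maps, \emph{Proc. London Math. Soc.} 128 (2024).
\bibitem{Fo} G.~Forni, On the equidistribution of unstable curves for pseudo-Anosov diffeomorphisms of compact surfaces, \emph{Ergodic Theory Dynam. Systems} 42 (2022).
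\bibitem{Ga} D.~Galli, A cohomological approach to Ruelle-Pollicott resonances and speed of mixing of Anosov diffeomorphisms, arXiv:2405.17045.
\bibitem{GL} S.~Gou\"ezel and C.~Liverani, Compact locally maximal hyperbolic sets for smooth maps: fine statistical properties, \emph{J. Differential Geom.} 79 (2008).
\bibitem{GJ} I.~P.~Goulden and D.~M.~Jackson, An inversion theorem for cluster decompositions of sequences with distinguished subsequences, \emph{J. London Math. Soc.} 20 (1979).
\bibitem{LT} G.~Liao and Y.~Tong, A prime orbit theorem for smooth surface diffeomorphisms, arXiv:2608.10971.
\bibitem{Pa1} R.~Pavlov, On controlled specification and uniqueness of the equilibrium state in expansive systems, \emph{Nonlinearity} 32 (2019).
\bibitem{Pa2} R.~Pavlov, On subshifts with slow forbidden word growth, \emph{Ergodic Theory Dynam. Systems} 42 (2022).
\bibitem{Si} Ya.~G.~Sinai, Dynamical systems with elastic reflections, \emph{Russian Math. Surveys} 25 (1970).
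\bibitem{Wa} P.~Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.
\bibitem{Yo} L.-S.~Young, Statistical properties of dynamical systems with some hyperbolicity, \emph{Ann. of Math.} 147 (1998).
\end{thebibliography}

\end{document}
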